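\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Strong approximation over function fields]{Strong approximation over function fields of curves, and some related finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over a complete valued field, and let $G$ be a simple simply connected $K$-group, possibly anisotropic. We prove that the closure of $G(K)$ in the adeles off $S$ contains $G(K_v)^+$ if and only if $v$ can be joined to $S$ within the part of the analytic curve where $G$ is isotropic. It follows that the Kneser--Platonov theorem holds unchanged over real curves, and that over $p$-adic curves strong approximation holds off some finite set exactly when the isotropic locus has finitely many components. Over $\Q(t)$, it fails off every finite set for every quaternion division algebra. This answers a question of Chernousov, Rapinchuk and Rapinchuk for local constant fields. We also show that their Condition (T) holds only for tori in dimension at least three, and we disprove their conjecture on Zariski torsors.
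\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically integral curve over a field $k$, let $K=k(C)$, and let $V$ be the set of closed points of $C$, which we call \emph{places}. Let $G$ be an absolutely almost simple simply connected $K$-group. Given a finite nonempty set $S\subset V$, we write $G(\A_S)$ for the restricted product of the groups $G(K_v)$ with $v\notin S$, and $H^S$ for the closure of $G(K)$ in it. The group $G$ has \emph{strong approximation off $S$} if $H^S=G(\A_S)$.

For finite $k$, Margulis \cite{Ma} and Prasad \cite{Pr} proved that this happens exactly when $G$ is isotropic at some place in $S$. Their result is the analogue of the Kneser--Platonov theorem over number fields (cf. \cite[Ch.~7]{PlRa}). In their work on the genus, Chernousov, Rapinchuk and Rapinchuk asked what happens for infinite $k$: when is there a finite $S$ for which $H^S$ is the whole adele group, or at least a large subgroup \cite[Question 4.3]{CRR}? They singled out anisotropic groups over local and finitely generated constant fields as the cases about which almost nothing is known. Our main goal is to solve this problem when $k$ is complete.

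So let $k$ be complete for a nontrivial absolute value, and let $X$ be the analytic curve attached to $C$. For $k=\C$ this is $C(\C)$, and for $k=\R$ it is $C(\C)$ modulo complex conjugation. For nonarchimedean $k$ it is the Berkovich curve, whose points are the places together with the absolute values of $K$ that extend the one on $k$. Each $x\in X$ thus gives a completion $K_x$, and we define the \emph{isotropic locus}
$$
I=\{\,x\in X \mid G \text{ is isotropic over } K_x\,\}.
$$
It is an open subset of $X$. For a field $F\supset K$, we let $G(F)^+$ denote the normal subgroup of $G(F)$ generated by the $F$-points of the unipotent radicals of parabolic $F$-subgroups.

\begin{thm}\label{T:main}
Let $k$ be complete, and let $v\notin S$ be a place at which $G$ is isotropic. Then $H^S$ contains $G(K_v)^+$ if and only if the connected component of $v$ in $I$ meets $S$.
\end{thm}

Thus the noncompactness condition of the classical theory is replaced by a connectedness condition. There is no restriction on the type of $G$, on its $K$-rank, or on the characteristic or residue characteristic of $k$. Over local fields we obtain a complete answer to the question.

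\begin{thm}\label{T:local}
{\rm (1)} Let $k=\R$. Then $G$ has strong approximation off $S$ if and only if it is isotropic at some place in $S$.

{\rm (2)} Let $k$ be a nonarchimedean local field. The following are equivalent:
\begin{itemize}
\item[(a)] $G$ has strong approximation off some finite set $S$;
\item[(b)] $H^S$ is open in $G(\A_S)$ for some finite set $S$;
\item[(c)] $I$ has finitely many connected components.
\end{itemize}
\end{thm}

Both alternatives in (2) occur for anisotropic groups; see Corollary \ref{C:prime} and Example \ref{E:six}. The obstruction persists over fields that are not complete, in particular over finitely generated ones.

\begin{thm}\label{T:fail}
Let $k$ be any field. Let $w$ be a discrete valuation of $K$ that is nontrivial on $k$ and whose residue field is transcendental over that of $k$. If $G$ is anisotropic over $K_w$, then $H^S$ is not open for any finite $S$.
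\end{thm}

\begin{cor}\label{C:prime}
Let $G=\mathrm{SL}_{1,D}$, where $D$ is a central division $K$-algebra of prime degree. Assume that $k$ is a $p$-adic field, or that $K=\Q(t)$, or that $k$ is a number field and $D$ is ramified at some place in $V$. Then $H^S$ is not open for any finite $S$.
\end{cor}

Earlier results concern mostly $K$-isotropic groups, where root subgroups reduce the problem to the Chinese Remainder Theorem; see Harder \cite{Ha}, Gille \cite[Cor.~5.11]{Gi}, Colliot-Th\'el\`ene \cite{CT} and Zhang \cite{Zh}. For anisotropic groups, Yamasaki \cite{Ya} proved strong approximation for quaternion algebras over $\R(x)$. Hu, Liu and Tian \cite{HLT} gave a spinor group over $k(x)$ for which it fails off $\infty$. That group is anisotropic at $\infty$, and they asked for an example that is isotropic there \cite[Remark 4.3]{HLT}; see Example \ref{E:indef}. The real case is close in spirit to the approximation theorems for sections over real curves in \cite{BW} and \cite{Wu}.

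The proof of Theorem \ref{T:main}, given in \S\ref{S:proof}, imitates the pushing of poles in Runge's theorem. Near a point of $I$, the group $G$ has unipotent subgroups defined over analytic functions. We use them to trade a pole at one place for a pole at any nearby place, and then move step by step to $S$. Each step is a nonlinear splitting problem of the kind solved by Cartan's lemma and by the patching method of Harbater, Hartmann and Krashen \cite{HHK} (see \cite{Me} for Berkovich curves). The idea of feeding a product of unipotent subgroups into the implicit function theorem is taken from Gille and Parimala \cite{GP}; such maps are sprays in the sense of Gromov \cite{Gr}. The converse comes from the maximum principle. The other results stated above are deduced in \S\ref{S:appl}.

In \S\ref{S:T} we turn to the finiteness property that motivated the question. Let $K$ now be a finitely generated field. A \emph{divisorial} set of places of $K$ is the set of valuations attached to the prime divisors of a normal model of finite type over $\Z$, and $\dim K$ is the dimension of such a model. A linear $K$-group satisfies \emph{Condition} (T) if, after finitely many of these places are removed, every adele is the product of an integral adele and a principal one. This condition for the groups $\mathrm{GL}_{1,D}$ was proposed in \cite{CRR} as a route to the finiteness of the genus in type $\mathsf{G}_2$. It holds for tori (\cite[Prop.~4.2]{CRR}, \cite{RR}), and it was observed in \cite[\S6]{CRR} that in dimension $\geqslant3$ it cannot hold for all $\mathrm{GL}_n$ with a single exceptional set. A weaker version for Zariski torsors was conjectured to hold in general \cite[Conjecture 5.2]{CRR}.

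\begin{thm}\label{T:T}
{\rm (1)} Let $K$ be finitely generated with $\dim K\geqslant3$. A connected reductive $K$-group satisfies Condition {\rm (T)} for a divisorial set of places if and only if it is a torus.

{\rm (2)} Let $R=\Z[1/2][s,t]$, and let $G$ be the multiplicative group of the Hamilton quaternions over $R$. For every nonempty open $U\subset\mathrm{Spec}\,R$, some Zariski $G$-torsor over $R$ is nontrivial over $U$. Thus Conjecture 5.2 of \cite{CRR} is false.
\end{thm}

Over finitely generated constant fields we obtain only a necessary condition for strong approximation. We do not settle Condition (T) in dimension two, or the finiteness of the genus in type $\mathsf{G}_2$.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Fix an embedding $G\subset\mathrm{SL}_n$. For a place $v$, we let $\cO_v\subset K_v$, $\fm_v$ and $k(v)$ be the valuation ring, its maximal ideal and the residue field. We call $v$ \emph{good} if the closure $\cG$ of $G$ in $\mathrm{SL}_n$ over $C$ is a semisimple group scheme at $v$; all but finitely many places are good. We write $G(\A)$ for the adele group over all places.

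\vskip2mm
\noindent{\bf 1. The isotropic locus.} We use the following standard properties of $X$ (cf. \cite[Ch.~3, 4]{Be1}). It is compact, connected and locally path-connected, and $V$ is dense in it. A connected open subset $W$ stays connected when a place is removed. It satisfies the identity theorem, and its meromorphic functions form a field $\cM(W)$. A nonconstant $h\in K$ defines an open and closed map from $X$ to the analytic projective line.

We also use two facts from \cite[\S6]{BT2}. If $U^{\pm}$ are the unipotent radicals of two opposite proper parabolic $F$-subgroups, then $U^+(F)$ and $U^-(F)$ generate $G(F)^+$. Since $G$ is simply connected, $G(F)^+$ contains the $F$-points of every $F$-split torus of $G$.

\begin{lemma}\label{L:spray}
Every $x\in I$ has a connected open neighborhood $W\subset I$ for which there is a morphism $\phi$ from an affine $m$-space to $G$, defined over $\cM(W)$, such that
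\begin{itemize}
\item $\phi(0)=1$ and the differential of $\phi$ at $0$ is surjective;
\item $\phi(K_w^m)$ generates $G(K_w)^+$ for every place $w\in W$.
\end{itemize}
\end{lemma}

\begin{proof}
The field of germs of meromorphic functions at $x$ is henselian and dense in $K_x$ (for $x\notin V$, see \cite[2.3.3]{Be2}). The scheme of proper parabolic subgroups of $G$ is smooth and has a $K_x$-point, so it has a point over this field. Hence $G$ is isotropic over $M=\cM(W)$ for some connected open $W\ni x$. Since $M$ embeds in $K_y$ for every $y\in W$, we have $W\subset I$.

Take $U^{\pm}$ as above over $M$. As varieties, they are affine spaces. The Lie algebra of $U^+$ contains a highest root space. This space generates $\mathrm{Lie}(G)$ as a $G$-module in every characteristic, because $G$ is simply connected. As $G(M)$ is Zariski-dense, there are $G(M)$-conjugates $U_1,\dots,U_l$ of $U^+$ whose Lie algebras span $\mathrm{Lie}(G)$. Let $\phi$ be the product map $U^+\times U^-\times U_1\times\dots\times U_l\to G$.
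\end{proof}

We call such sets $W$ \emph{small}.

\vskip2mm
\noindent{\bf 2. Runge's theorem.} The following form of Runge's theorem is surely known. We include the classical duality proof, adapted to an arbitrary nonarchimedean field.

\begin{lemma}\label{L:Runge}
Let $W\subset X$ be connected and open, and let $p\neq v$ be places in $W$. There is a nonconstant $h\in K$, regular outside $p$, such that $|h(v)|>\sup_{X\setminus W}|h|$.
\end{lemma}

\begin{proof}
Removing a place from $W$, we may assume that $Z=X\setminus W$ is nonempty. Then the inequality forces $h$ to be nonconstant.

Let $k$ be archimedean. On $C(\C)$, consider the function equal to $0$ near the preimage of $Z$ and to $1$ near the points above $v$. Every component of the preimage of $W$ contains a point above $p$. By \cite{BS}, our function can therefore be approximated by rational functions with poles only above $p$. If $k=\R$, we average the approximation with its conjugate.

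Now let $k$ be nonarchimedean. Put $C^\circ=C\setminus\{p\}$ and $R=k[C^\circ]$, and suppose that $|h(v)|\leqslant\sup_Z|h|$ for all $h\in R$. Join $p$ to $v$ by a path in $W$, and cover $Z$ by finitely many affinoid domains $Y_i$ that miss the path. Let $W_0$ be the component of $X\setminus\bigcup Y_i$ containing the path. Let $\mathscr{R}$ be the closure of $R$ in the Banach algebra $\mathscr{E}=\prod\cO(Y_i)$. By our assumption, evaluation at $v$ extends to a homomorphism $\mathscr{R}\to k(v)$.

On the affine surface $C^\circ\times C^\circ$, choose a section $\kappa$ of $\cO(\text{diagonal})$ that generates this sheaf at the point $v$ of the diagonal. For every affinoid $Y\subset W_0\setminus\{p\}$, it defines an element of $\mathscr{E}\,\widehat\otimes\,\cO(Y)$. Let $\ell$ be a continuous linear form on $\mathscr{E}$ that vanishes on $\mathscr{R}$. Then $\kappa_\ell=(\ell\otimes1)(\kappa)$ is an analytic function on $W_0\setminus\{p\}$.

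Take a nonconstant $t\in R$; then $(t\otimes1-1\otimes t)\kappa\in R\otimes R$. If $Y$ is close to $p$, then $|t|$ is larger on $Y$ than on all the $Y_i$. Expanding $(t\otimes1-1\otimes t)^{-1}$ in a geometric series, we find that $\kappa_\ell=0$ on $Y$. By the identity theorem, $\kappa_\ell=0$ everywhere.

The Banach space $\mathscr{E}/\mathscr{R}$ is of countable type, so continuous linear forms separate its points \cite[Ch.~3]{vR}. Hence $\kappa(\cdot,v)\in\mathscr{R}\otimes k(v)$. But $\kappa(\cdot,v)$ is a function on $C^\circ_{k(v)}$ whose only pole is a simple pole at the canonical rational point $v'$ above $v$. So $a_1\kappa(\cdot,v)=a_2$ for some $a_1,a_2\in R\otimes k(v)$ with $a_1(v')=0$ and $a_2(v')\neq0$. Applying the evaluation $\mathscr{R}\otimes k(v)\to k(v)$, we get a contradiction.
\end{proof}

\vskip2mm
\noindent{\bf 3. Moving a pole.} For a place $p$, let $H_p$ be the closure of $G(K)G(K_p)^+$ in $G(\A)$. It is a subgroup, since $G(K_p)^+$ is normal in $G(\A)$. The heart of the proof is the following statement.

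\begin{prop}\label{P:move}
If $p\neq v$ are places in the same small set $W$, then $G(K_v)^+\subset H_p$.
\end{prop}

\begin{proof}
\emph{Step 1: Passage to the line.} Take $h$ as in Lemma \ref{L:Runge} and put $T=1/h$. Then $p$ is the only zero of $T$, and there is $\rho_1>|T(v)|$ such that $\{|T|<\rho_1\}\subset W$. Let $F=k(T)$. For a closed point $q$ of the $T$-line, we use the notations $F_q$, $\cO_q$, $\fm_q$, and write $\pi_q$ for the monic irreducible polynomial of $q$ if $q\neq\infty$.

Let $\cM$ be the field of meromorphic functions on the disc $|T|<\rho_1$. Since $C\to\mathbb{P}^1$ is finite and flat, the meromorphic functions on the preimage of this disc form the ring $K\otimes_F\cM$. The smooth $F$-group $\mathbf{G}=\mathrm{R}_{K/F}(G)$ has the same rational and adelic points as $G$. By restriction of scalars, $\phi$ gives a morphism $\Phi$ from an affine $r$-space to $\mathbf{G}$, defined over $\cM$, with $\Phi(0)=1$ and with surjective differential at $0$. For $q$ in the disc, the map $\Phi$ on $F_q^r$ is the product of the maps $\phi$ on $K_w^m$ over all $w\mid q$.

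The variety $\mathbf{G}$ is closed in the affine $F$-space $\mathrm{M}_n(K)$. Choose affine coordinates $\xi=(\xi_1,\dots,\xi_d)$ and $\eta=(\eta_1,\dots,\eta_e)$ on this space, centered at $1$, such that the tangent space to $\mathbf{G}$ at $1$ is $\eta=0$. On $\mathbf{G}$ we then have an identity
\begin{equation}\label{E:eq}
\eta=Q(\xi,\eta),
\end{equation}
where $Q$ is a vector of polynomials over $F$ with no terms of degree $\leqslant1$.

Let $q_0\neq0$ be the point below $v$. Fix $x_{q_0}\in F_{q_0}^r$, and put $x_q=0$ for $q\neq q_0$. Let $a\geqslant1$, and let $\Sigma$ be a finite set of closed points that contains $q_0$ and $\infty$ but not $0$. We will find $\gamma\in\mathbf{G}(F)$ such that
\begin{itemize}
\item[(i)] the coordinates of $\gamma$ are regular outside $\Sigma\cup\{0\}$;
\item[(ii)] they are congruent to those of $\Phi(x_{q_0})$ modulo $\fm_{q_0}^a$, and they lie in $\fm_q^a$ for all other $q\in\Sigma$;
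\item[(iii)] $\gamma\in\Phi\bigl(k(\!(T)\!)^r\bigr)$.
\end{itemize}
This suffices. Indeed, (iii) gives $\gamma\in G(K_p)^+$, so the adele obtained from $\gamma$ by replacing its $p$-component with $1$ lies in $H_p$. As $a$ and $\Sigma$ grow, these adeles converge to the adele that equals $\Phi(x_{q_0})$ at $q_0$ and $1$ elsewhere. Hence $H_p$ contains $\phi(K_v^m)$, which generates $G(K_v)^+$.

\vskip1mm
\emph{Step 2: Banach algebras.} Choose a nonzero $\Delta\in k[T^{-1}]$ that vanishes to order at least $a$ at each point of $\Sigma$, and such that $\Delta Q$ has coefficients in $k[T^{-1}]$. Let $J$ be the Jacobian matrix of $\xi\circ\Phi$ at $0$, and let $\delta\in\cM$ be a nonzero $d\times d$ minor of $J$. Fix $\rho$ with $|T(v)|<\rho<\rho_1$ such that the circle $|T|=\rho$ contains no zero of $\Delta$ or $\delta$ and no pole of a coefficient of $\Phi$. We call $q$ \emph{inner} if $|T(q)|<\rho$, and \emph{outer} if $|T(q)|>\rho$.

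Let $B$ be the Banach algebra of series $\sum_{i\in\Z}c_iT^i$ over $k$ with finite norm $\sum|c_i|\rho^i$. Let $B_+$ and $B_-$ be the closed subalgebras of series with exponents $\geqslant0$ and $\leqslant0$, respectively. Taylor expansion gives homomorphisms $B_+\to\cO_q$ for inner $q$ and $B_-\to\cO_q$ for outer $q$.

If $q\neq\infty$ is outer, then $\pi_q\in B_+^\times$. If $q$ is inner, then $\pi_q$ is a power of $T$ times an element of $B_-^\times$. Every nonzero element of $\cM$ is a rational function times a function that is analytic and has no zeros on a disc of radius $>\rho$, and the latter lies in $B_+^\times$. So the elements of $\cM$ without poles on the circle form a subring of $B$. Those that also have no zeros there can be written as
\begin{equation}\label{E:factor}
T^su_+u_-\quad\text{with } s\in\Z,\ \ u_\pm\in B_\pm^\times .
\end{equation}

\vskip1mm
\emph{Step 3: An approximate solution.} Let $\Sigma_+$ be the finite set of inner points $q\neq0$ that lie in $\Sigma$ or are poles of a coefficient of $\Phi$. By continuity, there is $b\geqslant1$ such that for all $q\in\Sigma_+$ and $y\in F_q^r$,
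\begin{equation}\label{E:cont}
y\equiv x_q \pmod{\fm_q^b}\quad\Longrightarrow\quad\Phi(y)\equiv\Phi(x_q)\pmod{\fm_q^a}.
\end{equation}
Put $E=\prod_{q\in\Sigma_+}\pi_q^b$. By the Chinese Remainder Theorem, there are $c\geqslant0$ and $x\in\pi_{q_0}^{-c}k[T]^r$ with $x\equiv x_q\pmod{\fm_q^b}$ for all $q\in\Sigma_+$. Let $r_j$ be the remainder of $T^j$ modulo $E\pi_{q_0}^c$, and put $x^{(j)}=r_jT^{-j}x$. Then
$$
x^{(j)}-x\in E\cdot k[T,T^{-1}]^r .
$$
All roots of $E\pi_{q_0}^c$ have absolute value $<\rho$, so $\|r_j\|=O(\sigma^j)$ for some $\sigma<\rho$. Hence $x^{(j)}\to0$ in $B^r$.

\vskip1mm
\emph{Step 4: The correction.} We claim that for large $\nu$ the bounded linear map
$$
\Lambda\colon(ET^{-\nu}B_+)^r\times(\Delta B_-)^d\longrightarrow B^d,\qquad(y,z)\mapsto Jy-z,
$$
is surjective. By Cramer's rule, $J(B_+^r)\supset E_1\delta B_+^d$ for some polynomial $E_1$ with only inner zeros. Put $u=EE_1\delta$ and write $\Delta/u$ in the form \eqref{E:factor}. Then
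$$
uT^{-\nu}B_++\Delta B_-=uu_+\,(T^{-\nu}B_++T^sB_-)=B\quad\text{for }\nu\geqslant-s,
$$
which proves the claim. Fix such a $\nu$. The source of $\Lambda$ is a Banach space, since $E$ and $\Delta$ are units of $B$. By the open mapping theorem, there is $c_0>0$ such that every $w\in B^d$ has a preimage of norm at most $c_0\|w\|$.

Now consider the map
$$
\Theta_j(y,z)=\xi\Phi(x^{(j)}+y)-z=\Lambda(y,z)+R_j(y).
$$
The polynomial map $w\mapsto\xi\Phi(w)-Jw$ has no terms of degree $\leqslant1$. So for large $j$, the map $R_j$ is $1/(2c_0)$-Lipschitz on a fixed ball around $0$. Moreover, $R_j(0)\to0$. Starting from $\omega_0=0$, choose $\omega_{i+1}$ with
$$
\Lambda(\omega_{i+1}-\omega_i)=-\Theta_j(\omega_i),\qquad\|\omega_{i+1}-\omega_i\|\leqslant c_0\|\Theta_j(\omega_i)\|.
$$
For large $j$, the $\omega_i$ stay in the ball and $\|\Theta_j(\omega_{i+1})\|\leqslant\frac12\|\Theta_j(\omega_i)\|$. They converge to a zero $(y,z)$ of $\Theta_j$ of norm at most $2c_0\|R_j(0)\|$. Put
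$$
\gamma=\Phi(x^{(j)}+y).
$$
Its coordinates lie in $B$ and are as small as we like, and $\xi(\gamma)=z\in(\Delta B_-)^d$.

By \eqref{E:eq}, the vector $\eta(\gamma)/\Delta$ is a fixed point of the map
$$
w\mapsto\Delta^{-1}Q(z,\Delta w).
$$
As a function of $z/\Delta$ and $w$, this is a polynomial with coefficients in $k[T^{-1}]$ and with no terms of degree $\leqslant1$. For large $j$ it is therefore a contraction of a fixed small ball in $B^e$, and it preserves the closed subset $B_-^e$. So its unique fixed point in the ball lies in $B_-^e$. We conclude that \emph{all coordinates of $\gamma$ lie in $\Delta B_-$}.

\vskip1mm
\emph{Step 5: Rationality.} Let $\Pi=T\prod_{q\in\Sigma_+}\pi_q$. The coefficients of $\Phi$ and the entries of $x^{(j)}+y$ lie in $B_+[1/\Pi]$, and hence so does every coordinate $\theta$ of $\gamma$. For some $l$ we thus have
$$
\Pi^l\theta\in B_+\cap T^{l\deg\Pi}B_-,
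$$
so $\Pi^l\theta$ is a polynomial. Therefore $\theta\in F$, and $\theta$ has poles only in $\Sigma_+\cup\{0\}$.

For inner $q$, apply the homomorphism $B_+[1/\Pi]\to F_q$. It gives $\gamma=\Phi(y_q)$, where $y_q\in F_q^r$ is the image of $x^{(j)}+y$. Taking $q=0$, we get $\gamma\in\mathbf{G}(F)$ and (iii). For $q\in\Sigma_+$ we have $y_q\equiv x_q\pmod{\fm_q^b}$, so \eqref{E:cont} gives (i), and also (ii) at the inner points. At an outer point $q\in\Sigma$, the homomorphism $B_-\to\cO_q$ gives $\theta\in\Delta\cO_q\subset\fm_q^a$.
\end{proof}

\vskip2mm
\noindent{\bf 4. The obstruction.}

\begin{lemma}\label{L:max}
Let $W$ be a connected component of $I$ that does not meet $S$. Let $\gamma\in G(K)$, and let $h$ be a coefficient of its characteristic polynomial. If $h$ is regular outside $S$, then $|h|\leqslant2^n$ on $W$.
\end{lemma}

\begin{proof}
We first show that $|h(x)|\leqslant2^n$ for every $x\in X\setminus I$. Some power $g=\gamma^l$ with $l\geqslant1$ is semisimple if $\mathrm{char}\,k>0$; in characteristic zero, let $g$ be the semisimple part of $\gamma$. Then $g$ lies in a maximal $K_x$-torus. This torus is anisotropic, so every Galois-invariant homomorphism from its character group to $\R$ is zero.

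If $x\notin V$, we apply this to $\chi\mapsto\log|\chi(g)|$ and find that the eigenvalues of $\gamma$ have absolute value $1$. If $x\in V$, we apply it first to the valuation of $\chi(g)$, and find that the eigenvalues are units. We then apply it to the logarithm of the absolute value of the residue of $\chi(g)$, and find that the residues have absolute value $1$. In both cases $|h(x)|\leqslant2^n$.

Since $S\neq\emptyset$, we have $I\neq X$. This settles the case of constant $h$. Otherwise, every connected component of the open set $\{|h|>2^n\}$, poles included, is mapped by $h$ onto a disc around $\infty$. It therefore contains a pole of $h$, which is a point of $S$. This component is contained in $I$, so it cannot meet $W$.
\end{proof}

\vskip2mm
\noindent{\bf 5. Proof of Theorem \ref{T:main}.} By Proposition \ref{P:move} and symmetry, $H_v=H_p$ for any two places in a small set. The small sets cover $I$, and any two of them that meet have a place in common. Hence $H_p$ depends only on the connected component of $p$ in $I$. If the component of $v$ contains $s\in S$, then $G(K_v)^+\subset H_s$. Projecting to $G(\A_S)$, we get $G(K_v)^+\subset H^S$.

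Conversely, suppose that $G(K_v)^+\subset H^S$. Let $\lambda$ be a nontrivial cocharacter of $G$ over $K_v$, and let $c\in k^\times$ have large absolute value. Then $\lambda(c)\in G(K_v)^+$. Its characteristic polynomial has coefficients in $k$, and one of them has absolute value $>2^n$. Choose $\gamma\in G(K)$ that is close to $\lambda(c)$ at $v$ and integral outside $S\cup\{v\}$. The corresponding coefficient $h$ for $\gamma$ is regular outside $S$, and $|h(v)|>2^n$. By Lemma \ref{L:max}, the component of $v$ meets $S$. \hfill$\Box$

\section{Applications: local and finitely generated constant fields}\label{S:appl}

\noindent{\bf 1. Real curves.} We prove Theorem \ref{T:local}(1). The non-real places lie in $I$ and form a dense connected subset of $X$, so $I$ is connected. If $S\cap I=\emptyset$, strong approximation fails by Theorem \ref{T:main}.

Suppose that $S$ meets $I$. Then $H^S\supset G(K_v)^+$ for all $v\notin S$. At a non-real place $K_v\simeq\C(\!(t)\!)$, so $G$ is quasi-split and $G(K_v)^+=G(K_v)$. It remains to treat a real place $v\notin S$. Let $N=H^S\cap G(K_v)$, and let $e$ be twice the order of the automorphism group of the root system of $G$.

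\begin{lemma}\label{L:powers}
$N$ contains the $e$th power of every element of $G(K_v)$.
\end{lemma}

\begin{proof}
The variety of maximal tori of $G$ is smooth and rational, so its $K$-points are dense in its $K_v$-points. Hence the elements of $G(K_v)$ that lie in maximal $K$-tori are dense. Since $N$ is closed, it suffices to treat $g\in T(K_v)$ for a maximal $K$-torus $T$. Let $L$ be obtained by adjoining $\sqrt{-1}$ to the splitting field of $T$. Then $[L:K]$ divides $e$. Also, $L$ is the function field of a compact Riemann surface, in which the points above $C(\R)$ form a compact set $Y$ of measure zero.

We claim that there is a function in $L$ with prescribed nonzero Laurent jets at a finite set $\Sigma'$ and with no other zeros or poles on $Y$. Pick a point $o\notin Y\cup\Sigma'$. Choose $z_0$ with the given jets and with no poles outside $\Sigma'\cup\{o\}$. Choose $z_1\neq0$ that is regular outside $o$, vanishes to high order on $\Sigma'$, and does not vanish at the zeros of $z_0$ in $Y\setminus\Sigma'$. Then $z_0+\varepsilon z_1$ works for every $\varepsilon\in\C$ outside the null set $(-z_0/z_1)(Y)$.

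Let $\Sigma\not\ni v$ be a large finite set of real places. Since $T(L)\simeq(L^\times)^{\dim T}$, the claim gives $z\in T(L)$ that is close to $g$ above $v$, close to $1$ above $\Sigma$, and has unit coordinates above the other real places. Its norm $N_{L/K}(z)\in T(K)$ is close to $g^{[L:K]}$ at $v$, close to $1$ on $\Sigma$, and integral at the other real places. Its non-real components may be replaced by $1$ without leaving $H^S$. Hence $g^{[L:K]}\in N$.
\end{proof}

By Bruhat--Tits theory \cite[5.2]{BrT2}, a minimal parahoric subgroup of $G(K_v)$ has the form $\mathscr{P}(\cO_v)$, where $\mathscr{P}$ is smooth with connected fibers. Moreover, $G(K_v)=G(K_v)^+\mathscr{P}(\cO_v)$, because the affine Weyl group is generated by reflections represented in $G(K_v)^+$.

The kernel of $\mathscr{P}(\cO_v)\to\mathscr{P}(\R)$ is divisible, so it lies in $N$. The identity component of the Lie group $\mathscr{P}(\R)$ is generated by $e$th powers. Each of its other components meets a maximal split torus of the special fiber \cite[14.4]{BT1}. This torus lifts to a split torus over $\cO_v$, whose points lie in $G(K_v)^+\subset N$. Thus $N=G(K_v)$. The groups $G(K_v)$ with $v\notin S$ generate a dense subgroup of $G(\A_S)$, so $H^S=G(\A_S)$. \hfill$\Box$

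\vskip2mm
\noindent{\bf 2. Failure of strong approximation.} In this subsection $k$ is complete and nonarchimedean. We assume that $C$ and $G$ are defined over a dense subfield $k_0\subset k$ and over $K_0=k_0(C)$, respectively. The case $k_0=k$ is allowed.

\begin{lemma}\label{L:split}
For every nonempty open $O\subset X$, there are infinitely many places of $K_0$ that lie below points of $O$ and at which $G$ splits.
\end{lemma}

\begin{proof}
Let $K_0(\theta)$ be a finite separable splitting field of $G$. Over a dense open subset of $C$, the minimal polynomial of $\theta$ defines a finite \'etale cover $C'$ on which $\theta$ is invertible. Choose a point of $O$ in this subset that is algebraic over $k_0$, and a function $f\in K_0^\times$ that vanishes there. The map $f/\theta$ is open. So it takes every sufficiently small value $\varepsilon\in k_0^\times$ at some point $v'$ of $C'$ above $O$. If $v$ is the place of $K_0$ below $v'$, then $\theta(v')=f(v)/\varepsilon\in k_0(v)$. By Hensel's lemma, $K_0(\theta)$ embeds in the completion of $K_0$ at $v$.
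\end{proof}

A point $x\in X$ is of \emph{type} 2 if it is an absolute value whose residue field is transcendental over that of $k$. In that case $X\setminus\{x\}$ has infinitely many connected components \cite[Ch.~4]{Be1}.

\begin{prop}\label{P:fail}
{\rm (1)} If $X\setminus I$ contains a point of type 2, then $I$ has infinitely many components.

{\rm (2)} Suppose that $I$ has infinitely many components. Let $S$ be a finite set of places of $K_0$, and let $\Gamma\subset G(K_0)$ be the group of $S$-integral points. Then the reduction map $\Gamma\to\cG(k_0(v))$ fails to be surjective for infinitely many good places $v$ at which $G$ splits. In particular, the closure of $G(K_0)$ in its adele group off $S$ is not open.
\end{prop}

\begin{proof}
(1) By Lemma \ref{L:split}, every component of $X\setminus\{x\}$ meets $I$.

(2) Some component $W$ of $I$ contains no point above $S$. Apply Lemma \ref{L:split} to $W$, and discard the places that are not good. For each remaining $v$, Lemma \ref{L:max} shows that the characteristic polynomials of the elements of $\Gamma$, reduced at $v$, are bounded for an absolute value of $k_0(v)$. This is not so for the split group $\cG(k_0(v))$. Finally, an open closure would contain $\cG(\cO_v)$ for almost all $v$, and this would make the reduction map surjective.
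\end{proof}

\noindent\emph{Proof of Theorem \ref{T:fail}.} Over the completion of $k$ at $w$, the valuation $w$ defines a point of type 2 whose completed field is $K_w$. So Proposition \ref{P:fail} applies. \hfill$\Box$

\vskip2mm
\noindent{\bf 3. Nonarchimedean local fields.} Let $k$ be such a field.

\begin{lemma}\label{L:good}
Let $v$ be a good place. If $v\in I$, then $G(K_v)=G(K_v)^+$. If $v\notin I$, then $X\setminus I$ contains a point of type 2.
\end{lemma}

\begin{proof}
Put $k'=k(v)$. We have $\cO_v\simeq k'[\![t]\!]$, and over this ring $\cG$ is the constant group with fiber $\cG_v$. Thus $v\in I$ if and only if $\cG_v$ is isotropic.

If it is, then $G(K_v)=G(K_v)^+\cG(\cO_v)$ by \cite[Lemme 4.5]{Gi}. The kernel of $\cG(\cO_v)\to\cG_v(k')$ lies in $G(K_v)^+$, by Hensel's lemma applied to the map $\phi$ of Lemma \ref{L:spray} constructed for $\cG_v$ over $k'$. Finally, $\cG_v(k')=\cG_v(k')^+$ by the solution of the Kneser--Tits problem over local fields \cite{PrRa}.

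If $\cG_v$ is anisotropic, it is $\mathrm{SL}_{1,D}$ for a central division $k'$-algebra $D$ \cite{BrT3}. The place $v$ gives a rational point of $C_{k'}$. The analytic local ring there is henselian, so $\cG$ is constant on a closed disc $|t|\leqslant1$ around this point, for a suitable coordinate $t$. The Gauss norm on $D[t]$ is multiplicative. Hence $D$ remains a division algebra over the completion of $k'(t)$ for the Gauss norm. The image of the Gauss point in $X$ is therefore a point of type 2 outside $I$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T:local}(2).} Clearly (a) implies (b), and (b) implies (c) by Proposition \ref{P:fail}(2). Assume (c). By Proposition \ref{P:fail}(1) and Lemma \ref{L:good}, every good place $v$ lies in $I$ and satisfies $G(K_v)=G(K_v)^+$. Let $S$ contain all places that are not good and a place from each component of $I$. By Theorem \ref{T:main}, $H^S$ contains $G(K_v)$ for every $v\notin S$, so $H^S=G(\A_S)$. \hfill$\Box$

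\vskip2mm
\noindent{\bf 4. Division algebras.}

\vskip1mm
\noindent\emph{Proof of Corollary \ref{C:prime}.} First let $k$ be $p$-adic. We claim that $D$ has a nonzero value at infinitely many places. If $D$ is unramified on $C$, it has a nonzero value at some place $v$ by Lichtenbaum's duality theorem \cite{Li}, and hence at all nearby $k(v)$-points. If $D$ is ramified at $v$ with residue $\chi$, its values at the nearby $k(v)$-points are $\beta+(\chi,c)$, where $\beta$ is fixed and $c$ runs through all small elements of $k(v)^\times$. Infinitely many of these are nonzero by local class field theory. This proves the claim. As the degree of $D$ is prime, $G$ is anisotropic at some good place. By Lemma \ref{L:good} and Proposition \ref{P:fail}(1), $I$ has infinitely many components.

In the other two cases, $D$ remains a division algebra over $k_\fp(C)$ for some finite prime $\fp$. For ramified $D$, this follows from Chebotarev's theorem applied to a residue. An unramified algebra over $\Q(t)$ is constant, and we use the reciprocity law. In all cases Proposition \ref{P:fail}(2) now applies. \hfill$\Box$

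\begin{example}\label{E:six}
Let $K=\Q_p(T)$, and let $\chi_2$ and $\chi_3$ be unramified characters of $\Q_p$ of orders $2$ and $3$. Put
$$
D=\Bigl(\chi_2,\,1-\frac pT\Bigr)\otimes\Bigl(\chi_3,\,1-\frac p{T-1}\Bigr).
$$
The factors are ramified at $0$ and $1$, respectively, so $D$ is a division algebra of degree $6$. Principal units are norms from unramified extensions. Hence the first factor splits wherever $|T|\geqslant1$, and the second splits wherever $|T-1|\geqslant1$. Thus $I=X$, and the anisotropic group $\mathrm{SL}_{1,D}$ has strong approximation off a finite set.
\end{example}

\begin{example}\label{E:indef}
Let $k=\C(\!(t)\!)$, and let $D$ be the quaternion algebra $(t,\,x^2-x)$ over $k(x)$. It splits at $x=\infty$ and is ramified at the $t$-adic Gauss valuation. The group $\mathrm{SL}_{1,D}$ is the spinor group of a ternary form that is isotropic at $\infty$. By Theorem \ref{T:fail}, it does not have strong approximation off $\infty$. This answers the question in \cite[Remark 4.3]{HLT}.
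\end{example}

\section{Condition (T) in higher dimensions}\label{S:T}

The paper \cite{CRR} works with \emph{rational} adeles, whose components lie in $G(K)$ rather than in $G(K_v)$. The following standard fact allows us to pass between the two versions.

\begin{lemma}\label{L:WA}
Let $G$ be a reductive group over a field $K$, and let $v$ be a discrete valuation such that $G$ splits over $K_v$. Then the closure of $G(K)$ in $G(K_v)$ contains the $K_v$-points of all root subgroups.
\end{lemma}

\begin{proof}
The variety of maximal tori is smooth and rational. So every split maximal $K_v$-torus is conjugate to a $K$-torus $T$ by an element arbitrarily close to $1$. If $L\subset K_v$ is the splitting field of $T$, the norm map $T(L\otimes_KK_v)\to T(K_v)$ is surjective, and hence $T(K)$ is dense in $T(K_v)$. The closure therefore contains all split maximal tori. A root element is a commutator $t\cdot ut^{-1}u^{-1}$, that is, a product of elements of two such tori.
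\end{proof}

In particular, the negative results of \S\ref{S:appl}.2 hold for rational adeles. The positive results pass to rational adeles by restriction.

\vskip2mm
\noindent{\bf 1. Proof of Theorem \ref{T:T}(1).} Tori satisfy (T) by \cite[Prop.~4.2]{CRR}. Let $G\subset\mathrm{GL}_n$ be connected reductive and not a torus, and suppose that it satisfies (T). Triviality of the class set is preserved when places are removed. So there is a regular affine model $\mathrm{Spec}\,R$ of $K$ whose set of divisorial places has trivial class set. We may also assume that the closure $\cG$ of $G$ in $\mathrm{GL}_{n,R}$ is reductive and splits over a finite \'etale Galois extension $R'$ of $R$.

By Chebotarev's theorem, some maximal ideal of $R$ splits completely in $R'$. Let $A$ be its local ring, and let $A'$ be the localization of $R'\otimes_RA$ at one of the maximal ideals above it. Since $\dim K\geqslant3$, the ring $A'$ has a regular system of parameters of the form $\pi,y,z,\dots$. We choose $\pi$ in $R'\otimes_RA$ and invertible at the other maximal ideals.

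Then $A'/\pi$ is finite and unramified over $A$, with the same residue field. By Nakayama's lemma, $A'/\pi=A/\fp$ for a prime $\fp$ of height one. The ring $A'/\fp A'$ is regular and local, of the same dimension as $A'/\pi$, so $\fp A'=\pi A'$. If $v$ is the place defined by $\fp$, then $A'$ embeds in $\cO_v$, and $G$ splits over $K_v$.

Let $u\colon\mathbb{G}_a\to\cG_{A'}$ be a root subgroup. Consider the adele with component $u(y/z\pi)$ at $v$ and $1$ elsewhere. By Lemma \ref{L:WA}, it differs from a rational adele by an integral one. As the class set is trivial, there is $\gamma\in G(K)$ that is integral at all places other than $v$ and satisfies $\gamma\,u(-y/z\pi)\in\cG(\cO_v)$. Since $A'$ is normal,
$$
\gamma\in\mathrm{GL}_n(A'[1/\pi])\qquad\text{and}\qquad\gamma\,u(-y/z\pi)\in\mathrm{GL}_n(A'[1/z]).
$$
In each of the regular local rings $A'/(y)$ and $A'/(y-z)$, the elements $\pi$ and $z$ are coprime. Reducing modulo $y$, we see that $\gamma$ becomes an element of $\mathrm{GL}_n(A'/(y))$. Reducing modulo $y-z$, we see that $\gamma\,u(-1/\pi)$ becomes an element of $\mathrm{GL}_n(A'/(y-z))$. Reducing both further, we get
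$$
u(-1/\pi)\in\mathrm{GL}_n(A'/(y,z)).
$$
This is absurd, since $u$ is a closed immersion and $\pi$ is not a unit. \hfill$\Box$

\begin{remark}
The argument uses only that $\gamma\in\mathrm{GL}_n(K)$, and $n$ may be increased at will. So the stable version of (T) in \cite[Remark 3.9]{CRR} fails as well. For divisorial sets in dimension $\geqslant3$, the hypotheses of \cite[Theorem 3.8 and Proposition 3.11]{CRR} are therefore never satisfied.
\end{remark}

\vskip1mm
\noindent{\bf 2. Proof of Theorem \ref{T:T}(2).} As in Theorem \ref{T:fail}, the obstruction is a valuation at which $G$ is anisotropic, here the line at infinity. We use the modules of Ojanguren and Sridharan \cite{OS}. For a ring $A$, let $\mathbb{H}_A$ be the Hamilton quaternions over $A$, with standard generators $i,j$. Zariski $G$-torsors correspond to right $\mathbb{H}_R$-modules that are locally free of rank one.

We may assume that $U=\mathrm{Spec}\,R[1/h]$ with $h\neq0$. Let $h_0(s,t)$ be the homogeneous part of $h$ of top degree. Choose an integer $c$ with $h_0(c,1)\neq0$, and an odd prime $p$ that does not divide $h_0(c,1)$. Let $P$ be the kernel of
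$$
\mathbb{H}_R^2\to\mathbb{H}_R,\qquad(a,b)\mapsto(s-ct+i)\,a+(pt+j)\,b.
$$
This map is surjective, because the commutator of the two coefficients is the unit $2ij$. So $P\oplus\mathbb{H}_R\simeq\mathbb{H}_R^2$. By cancellation over semilocal rings, $P$ is locally free of rank one.

Suppose that $P[1/h]$ is free. Put $\pi=1/t$ and $y=s/t-c$, and let $A$ be the localization of $\Z[\pi,y]$ at $(p,\pi,y)$. It is a regular local ring of dimension three. By the choice of $c$ and $p$, we have $R[1/h]\subset A[1/\pi]$. Let $N$ be the kernel of
$$
\psi\colon\mathbb{H}_A^2\to\mathbb{H}_A,\qquad(a,b)\mapsto(y+\pi i)\,a+(p+\pi j)\,b.
$$
Then $N[1/\pi]$ is free of rank one. We may choose a generator $g\in N$ that is not divisible by $\pi$ in $\mathbb{H}_A^2$. The ring $\mathbb{H}_A/\pi$ embeds in the division algebra $\mathbb{H}_{\Q(y)}$. So for $\lambda\in\mathbb{H}_A$, the vector $g\lambda$ is divisible by $\pi$ only if $\lambda$ is. It follows that $N=g\mathbb{H}_A$, which is a free $A$-module. Hence $\mathrm{Coker}\,\psi$ has projective dimension at most two over $A$.

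On the other hand, $\mathrm{Coker}\,\psi$ is nonzero and is killed by $\pi^2$, $y^2+\pi^2$ and $p^2+\pi^2$. It thus has finite length, and its projective dimension is three by the Auslander--Buchsbaum formula. This contradiction shows that $P$ is not free over $U$. \hfill$\Box$

\begin{remark}
Dimension three is also critical for the Geometric Finiteness Conjecture stated in \cite{IR}. For $k=\C$, it predicts that a reductive group over $\C(Y)$ has finitely many forms with good reduction at all prime divisors of the normal variety $Y$. A theorem of Totaro \cite{To} implies directly that this is false. If $Y$ is a very general principally polarized abelian threefold, then $\mathrm{CH}^2(Y)/2$ is infinite. By the Bloch--Ogus sequence, $H^3(\C(Y),\mu_2)$ then has infinitely many unramified classes. Each is a symbol, since $\C(Y)$ is a $C_3$-field. Each vanishes over every divisorial completion, since the residue fields have cohomological dimension two. So there are infinitely many groups of type $\mathsf{G}_2$ over $\C(Y)$ that split at all divisors. This does not affect the conjecture over finitely generated fields.
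\end{remark}

\end{document}
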